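# Asymptotic equivalence for independent observations and discretely observed functional data

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that discretely observed functional data are asymptotically equivalent, in Le Cam's sense, to one explicit Gaussian shift experiment. Every decision problem about the mean with bounded loss can therefore be solved in that experiment. The curves may be independent with an arbitrary law of bounded variance, or may form a nonstationary Gaussian time series. The mean needs only Hölder smoothness $s>d/2$ on a $d$-dimensional domain. The main tool is a finite-sample bound on the Le Cam distance between an exponential family generated by independent bounded vectors and its Gaussian counterpart. The bound involves neither the dimension nor any condition on the covariance, and it remains small far outside the contiguous range. It also shows that density estimation on $[0,1]^d$ is equivalent to Gaussian white noise for all $d$ and all $s>d/2$, which extends Nussbaum's theorem to every dimension. As an application, we find the power envelope for relevant hypotheses under sparse sampling.

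**Keywords:** Asymptotic equivalence, Density estimation, Functional time series, Le Cam distance, Relevant hypotheses.

## 1 Introduction

Samples of curves are now routine in many sciences, and their statistical theory is well developed; see Bosq (2000) and Horváth and Kokoszka (2012).

The curves themselves are seldom available. What one records is
$$Y_{ij}=m(X_{ij})+\xi_i(X_{ij})+\sigma(X_{ij})\varepsilon_{ij},\qquad 1\le i\le n,\ 1\le j\le N_i. \tag{1.1}$$
Here $m$ is the mean function on $[0,1]^d$, the $\xi_i$ are centered random curves, the $X_{ij}$ are random design points, and the $\varepsilon_{ij}$ are measurement errors.

The theory of (1.1) has been built one problem at a time. Cai and Yuan (2011) and Zhang and Wang (2016) found how estimation rates change between sparse and dense sampling. Patilea and Saidi (2026) and Mostafaiy and Dawood (2026) studied goodness-of-fit tests. Building on Dette, Kokot and Volgushev (2020), Cai and Hu (2025) tested the relevant hypotheses
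$$H_0:\|m\|_2^2\le\Delta\quad\text{vs.}\quad H_1:\|m\|_2^2>\Delta. \tag{1.2}$$
They found that the sampling frequency changes the variance of their statistic but not its $n^{-1/2}$ rate. Their argument approximates one statistic by a Gaussian process, so it does not tell how much information the data contain.

Our goal is to approximate the experiment itself. The Le Cam distance $\mathsf D(\mathcal E,\mathcal F)$ is the infimum of all $\delta$ such that each experiment can be mapped, by a Markov kernel free of the parameter, to within total variation $\delta$ of the other, uniformly in the parameter. When it tends to zero, the two experiments have asymptotically the same attainable risks for every bounded loss (Le Cam, 1986).

The results have three parts:

- **A general bound.** Theorem 2.1 compares an exponential family generated by independent bounded vectors with a Gaussian shift, in any dimension.
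- **Densities.** Theorem 2.3 gives equivalence with white noise for all $d$ and $s>d/2$.
- **Functional data.** Theorems 3.1 and 3.2 identify the Gaussian experiment that is equivalent to (1.1).

We now review the closest earlier work. Le Cam (1985) and Mammen (1987) approximated independent experiments by Gaussian ones under restrictions on the dimension. Brown and Low (1996) and Nussbaum (1996) proved equivalence with white noise for univariate regression and density estimation when $s>1/2$, and Brown and Zhang (1998) showed that this threshold is sharp. Refinements for densities are due to Carter (2002), Brown et al. (2004) and Ray and Schmidt-Hieber (2018). Grama and Nussbaum (2002) treated univariate regression with non-Gaussian errors. With Gaussian errors, Reiß (2008) reached $s>d/2$, and Schmidt-Hieber (2014) and Dette and Kroll (2022) allowed dependence. We know of no result that reaches $s>d/2$ for densities when $d\ge2$, and of no equivalence theorem for (1.1).

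The sharp proofs for non-Gaussian data cut the domain into independent cells and apply one-dimensional quantile couplings. Piecewise constant approximations cannot use smoothness beyond $s=1$. Moreover, in (1.1) the cells are not independent, since each curve links distant points. Our proof of the general bound uses no cells.

Several ingredients are borrowed. The comparison of coupled likelihood ratios and the two-step localization come from Le Cam and Nussbaum. We build the Gaussian vector from the innovations of a Gaussian channel, as in the martingale embedding of Eldan, Mikulincer and Zhai (2020). Our use of exchangeable pairs for smoothed scores follows Bonis (2020) and Fang and Koike (2023). The main new step controls the construction under alternatives that are far from the base measure. It rests on the fact that, after Gaussian smoothing, a tilt can be traded for a translation.

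Section 2 treats independent experiments, Section 3 functional data, and Section 4 relevant hypotheses. All proofs are in the supplementary materials.

## 2 Gaussian approximation of independent experiments

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_p$ for $L^p$ norms. Let $\mathcal H(s,M)$ be the Hölder ball of smoothness $s$ and radius $M$ on $[0,1]^d$, and put
$$r_n=n^{-(2s-d)/(4s+2d)}.$$

For a nonnegative quadratic form $\mathcal I$, let $\mathcal G(\mathcal I)$ be the Gaussian shift experiment with information $\mathcal I$. In it one observes a Gaussian process $Z(g)$ with mean $\mathcal I(m,g)$ and covariance $\mathcal I(g,g')$, where $m$ is the parameter. Equivalently, one observes $Am$ in standard Gaussian noise, for any linear map $A$ into a Hilbert space with $|Am|^2=\mathcal I(m)$. Informations add over independent experiments, and two shifts at distance $\delta$ are within total variation $\delta$.

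### 2.1 Bounded exponential families

Under $P_0$, let $\zeta_1,\dots,\zeta_n$ be independent centered vectors in $\mathbb R^D$ with $|\zeta_i|\le1$. Let $S=\sum_i\zeta_i$ have covariance $\Sigma$, and define
$$\frac{dP_h}{dP_0}=\frac{e^{\langle h,S\rangle}}{E_0e^{\langle h,S\rangle}},\qquad |g|_4=\Big(\sum_iE_0\langle g,\zeta_i\rangle^4\Big)^{1/4},\qquad \omega(h)=\sup_{|F|\le1}|F(\Sigma)h|_4^2 .$$
The supremum is over real functions $F$ on the spectrum of $\Sigma$.

**Theorem 2.1.** *There is an absolute constant $C$ such that, for all $n$, $D$ and $H\subset\mathbb R^D$,*
$$\mathsf D\big(\{P_h\}_{h\in H},\{N(\Sigma h,\Sigma)\}_{h\in H}\big)\le C\log(2n)\,\sup_{h\in H}\{|h|+\omega(h)\}.$$

The term $|h|$ bounds the influence of one observation, and $\omega(h)$ measures the curvature of the model. The total information $h^\top\Sigma h$ does not appear. In our applications it can grow like a power of $n$, so that $P_h$ and $P_0$ are nearly singular. The dimension $D$ will be much larger than $n$.

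### 2.2 Extension to sieves and multivariate densities

Let $P$ be a law on any measurable space. Let $\mathcal W_0\subset\dots\subset\mathcal W_L$ be finite-dimensional spaces of centered functions, and let $B_j>0$ satisfy $\|v\|_\infty^2\le B_j\|v\|_2^2$ on $\mathcal W_j$, with norms taken under $P$. For $v\in\mathcal W_L$, let $v_j$ be its component in $\mathcal W_j\ominus\mathcal W_{j-1}$, where $\mathcal W_{-1}=\{0\}$. Let $P_v\propto e^vP$.

**Theorem 2.2.** *For any parameter set $H\subset\mathcal W_L$, the distance between $\{P_v^{\otimes n}\}$ and $\mathcal G(n\|\cdot\|_2^2)$ is at most*
$$C\log(2n)\sup_{v\in H}\Big[\Big\{(L+1)\sum_jB_j\|v_j\|_2^2\Big\}^{1/2}+\sqrt n\Big(\sum_j\|v_j\|_4\Big)^2\Big],$$
*where $C$ is absolute.*

In the remaining theorems, $a$ is an absolute constant and $C$ depends only on $d,s,M$ and $c_0>0$.

**Theorem 2.3.** *Let $d\ge1$ and $s>d/2$, and let $p$ range over the densities in $\mathcal H(s,M)$ with $p\ge c_0$. The distance between $n$ independent draws from $p$ and the white noise experiment*
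$$dZ(x)=2\sqrt{p(x)}\,dx+n^{-1/2}dW(x),\qquad x\in[0,1]^d,$$
*is at most $C\{\log(2n)\}^ar_n$.*

**Remark 1.** For $d=1$ and $1/2<s\le1$, Ray and Schmidt-Hieber (2018) showed that $r_n$ is the exact order of this distance. The power of $n$ thus cannot be improved in general.

## 3 Equivalence for functional means

### 3.1 Independent curves

We impose the following assumptions on (1.1).

- **(A1)** $m\in\mathcal H(s,M)$ with $s>d/2$.
- **(A2)** The $N_i$ are i.i.d. in $\{1,\dots,\bar N\}$, the $X_{ij}$ are i.i.d. with density $f$, and the $\varepsilon_{ij}$ are i.i.d. $N(0,1)$. These three families and the curves are mutually independent. Both $f$ and $\sigma$ take values in $[c_0,1/c_0]$.
- **(A3)** The $\xi_i$ are i.i.d., jointly measurable and centered, with $\sup_xE\xi_i(x)^2\le1/c_0$.

The parameter is $m$. As is usual for equivalence theorems, the other components are known, and they may vary with $n$. Assumption (A3) requires neither Gaussianity nor any smoothness of the curves.

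For a generic curve put $U_j=\xi(X_j)+\sigma(X_j)\varepsilon_j$ and $\mathcal Z=(N,(X_j,U_j)_{j\le N})$. Define
$$\ell(g)=\sum_{j\le N}\frac{g(X_j)}{\sigma(X_j)}E[\varepsilon_j\mid\mathcal Z],\qquad \mathcal I(g)=E\,\ell(g)^2. \tag{3.1}$$

**Theorem 3.1.** *Under (A1)–(A3), the distance between the experiment (1.1) and $\mathcal G(n\mathcal I)$ is at most $C\{\bar N\log(2n)\}^ar_n$.*

The experiments are therefore equivalent whenever $\bar N\le n^b$ with $b<(2s-d)/\{a(4s+2d)\}$. For large $s/d$, this range extends beyond $n^{d/(2s)}$, the usual boundary between sparse and dense sampling. The sampling scheme and the law of the curves enter only through $\mathcal I$.

**Remark 2.** For Gaussian curves, $\mathcal I$ is the generalized least squares information familiar from clustered data (Lin et al., 2004). In general it involves the nonlinear predictors $E[\varepsilon_j\mid\mathcal Z]$, and is not determined by the covariance function.

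### 3.2 Extension to functional time series

We now replace (A3) by a condition that allows nonstationary dependence.

- **(B1)** The curves are jointly Gaussian, measurable and centered, and $|\mathrm{Cov}(\xi_i(x),\xi_k(y))|\le c_0^{-1}e^{-c_0|i-k|}$.

Let $V$ be the covariance matrix of all observations given the design, and let $g(X)$ be the vector of all $g(X_{ij})$. Put $\mathcal I_n(g)=E\{g(X)^\top V^{-1}g(X)\}$.

**Theorem 3.2.** *Under (A1), (A2) and (B1), the distance between the experiment (1.1) and $\mathcal G(\mathcal I_n)$ is at most $C\{\bar N\log(2n)\}^ar_n$.*

## 4 Application

Theorems 3.1 and 3.2 transfer every test between the data and the Gaussian experiment, with a uniformly small change in its power function. This applies to (1.2) for every threshold $\Delta$, including thresholds that tend to zero. For fixed $\Delta>0$, let
$$\tau_*^2(m)=\sup_{g\ne0}\langle m,g\rangle^2/\mathcal I(g).$$

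**Corollary 4.1.** *Assume (A1)–(A3), with the known components not depending on $n$. Let $m$ have Hölder norm below $M$ and satisfy $\|m\|_2^2=\Delta$. Let $g$ have finite Hölder norm, with $c=2\langle m,g\rangle>0$. If tests of (1.2) have asymptotic level $\alpha$ uniformly over the null, then the upper limit of their power at $m+n^{-1/2}g$ is at most*
$$\Phi\big(c/\{2\tau_*(m)\}-z_{1-\alpha}\big).$$
*One sequence of tests attains this bound for all such $m$ and $g$.*

The gain over pooled least squares can be large. Take a uniform design, $\sigma=1$, a fixed $N\ge2$, and curves that are random constants with variance $\lambda$. Suppose $\int m=0$. The variance factor $\tau_n^2(m)$ of Cai and Hu (2025) then tends to $(1+\lambda)\Delta/N$. The contrasts $\varepsilon_j-\bar\varepsilon$ are functions of $\mathcal Z$, so $\mathcal I(g)\ge(N-1)\mathrm{Var}\,g(X_1)$ and $\tau_*^2(m)\le\Delta/(N-1)$. The ratio of the two variances is unbounded in $\lambda$.

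## 5 Concluding remark

A single finite-sample bound reduces multivariate density estimation and non-Gaussian functional data to Gaussian shift experiments. A separate argument does the same for Gaussian functional time series. The results have three limitations. The law of the curves is treated as known, so the optimal test of Corollary 4.1 is a benchmark and is not free of nuisance parameters. Serial dependence and non-Gaussianity are handled separately. Finally, we have not optimized the exponent $a$, so very dense sampling is not covered.

## Supplementary materials

### S.1 Technical lemmas

In Sections S.1 and S.2 all constants are absolute. Write $\|F\|_\psi=\sup_{p\ge1}\|F\|_p/p$. Up to a constant, this is the scale of the exponential tail of $F$.

We use two forms of Bernstein's inequality. Let $S$ be a sum of independent vectors of norm at most one, with mean $\mu$ and covariance $\Sigma$. Let $V_i\in[0,b]$ be independent. For $p\ge1$,
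$$\|\langle w,S-\mu\rangle\|_p\le C\{(p\,w^\top\Sigma w)^{1/2}+p|w|\},\qquad \Big\|\sum_iV_i\Big\|_p\le C\Big(\sum_iEV_i+pb\Big). \tag{S.1}$$

**Lemma S.1.** *For $0<b\le1$ there are functions $\tau_b,\rho_b$ with $|\tau_b(y)-1|\le Cb(1+|y|)$ and $|\rho_b|\le Ce^{-4/b^2}$ such that, for $z\sim N(0,1)$ and bounded measurable $\phi$,*
$$E[bz\,\phi(z)]=E[\tau_b(z)\{\phi(z+b)-\phi(z)\}]+E[\rho_b(z)\phi(z)].$$

*Proof.* Let $\varphi$ be the normal density and $\kappa(y)=y\varphi(y)$. Put
$$k_+(y)=b\sum_{j\ge1}\kappa(y+jb),\qquad k_-(y)=-b\sum_{j\le0}\kappa(y+jb).$$
Both satisfy $k(y-b)-k(y)=b\kappa(y)$. Let $k=k_+$ on $[0,\infty)$ and $k=k_-$ on $(-\infty,0)$. The identity holds with $\tau_b=k/\varphi$ and $\rho_b(y)=\{b\kappa(y)-k(y-b)+k(y)\}/\varphi(y)$.

For $y\ge0$, $k(y)$ is a Riemann sum for $\int_y^\infty\kappa=\varphi(y)$. Its error is at most $b\int_y^\infty|\kappa'|\le Cb(1+y)\varphi(y)$. The case $y<0$ is the same, with $-\int_{-\infty}^y\kappa=\varphi(y)$.

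The function $\rho_b\varphi$ vanishes outside $[0,b)$, where it equals $b\sum_{j\in\mathbb Z}\kappa(y+jb)$. By Poisson summation, this is at most $\sum_{l\ne0}(2\pi|l|/b)e^{-2\pi^2l^2/b^2}\le Ce^{-4/b^2}$ in absolute value. ∎

The next lemma says that the best predictor of $S$ from a noisy copy is nearly linear.

**Lemma S.2.** *Let $S=\sum_{i\le n}\zeta_i$, with independent $\zeta_i$ of norm at most one, have mean $\mu$ and covariance $\Sigma$. Let $S_t=S+\sqrt t\,\eta$ with $\eta$ an independent standard Gaussian vector. Put $R_t=\Sigma(\Sigma+t)^{-1}$ and*
$$e_t(x)=E[S\mid S_t=x]-\mu-R_t(x-\mu).$$
*If $t\ge4+\log n$, then $\|\langle v,e_t(S_t)\rangle\|_\psi\le C|v|$ for all $v$.*

*Proof.* Let $w=t(\Sigma+t)^{-1}v$. Then $|w|\le|v|$, $|\Sigma w|\le t|v|$ and $w^\top\Sigma w\le t|v|^2$. Also
$$\langle v,e_t(S_t)\rangle=E\big[\langle w,S-\mu\rangle-t^{-1/2}\langle\Sigma w,\eta\rangle\,\big|\,S_t\big]. \tag{S.2}$$
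For $p\ge t$, (S.1) bounds the $L^p$ norm by $C(\sqrt{pt}+p)|v|\le Cp|v|$. It remains to treat $2\le p\le t$.

Let $\zeta_i'$ be independent copies of the $\zeta_i$, and put
$$D_i=\zeta_i'-\zeta_i,\quad \gamma_i=\langle w,D_i\rangle,\quad b_i=|D_i|/\sqrt t\le1,\quad z_i=\langle D_i,\eta\rangle/|D_i|.$$
Terms with $D_i=0$ are set to zero. Increasing $z_i$ by $b_i$ adds $D_i$ to $S_t$. Applying Lemma S.1 conditionally gives
$$E[\gamma_ib_iz_i\phi(S_t)]=E[\gamma_i\tau_{b_i}(z_i)\{\phi(S_t+D_i)-\phi(S_t)\}]+E[\gamma_i\rho_{b_i}(z_i)\phi(S_t)].$$
Exchanging $\zeta_i$ and $\zeta_i'$ turns $E[\gamma_i\tau_{b_i}(z_i)\phi(S_t+D_i)]$ into $-E[\gamma_i\tau_{b_i}(-z_i)\phi(S_t)]$. Moreover, $E[\gamma_i\phi(S_t)]=-E[\langle w,\zeta_i-E\zeta_i\rangle\phi(S_t)]$. Hence
$$E[\langle w,\zeta_i-E\zeta_i\rangle\mid S_t]=E[T_i-\tfrac12\gamma_i\rho_{b_i}(z_i)\mid S_t],$$
where
$$T_i=\tfrac12\gamma_i\{b_iz_i+\tau_{b_i}(z_i)+\tau_{b_i}(-z_i)-2\}.$$

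Since $D_i$ is symmetric, $E[T_i\mid\eta]=t^{-1/2}\langle\mathrm{Cov}(\zeta_i)w,\eta\rangle$. Thus (S.2) is the conditional expectation of
$$\sum_i(T_i-E[T_i\mid\eta])-\tfrac12\sum_i\gamma_i\rho_{b_i}(z_i).$$
The second sum is at most $Cne^{-t}|v|\le C|v|$ in absolute value.

Given $\eta$, the $T_i$ are independent, and $|T_i|\le Ct^{-1/2}|\gamma_i|(1+|z_i|)$. Apply symmetrization and Khintchine's inequality given $\eta$, and then Minkowski's inequality given the $D_i$. The first sum has $L^p$ norm at most
$$C\sqrt p\,\Big\|\sum_iT_i^2\Big\|_{p/2}^{1/2}\le Cp\,t^{-1/2}\Big\|\sum_i\gamma_i^2\Big\|_{p/2}^{1/2}\le Cp\,t^{-1/2}(w^\top\Sigma w+p|w|^2)^{1/2}\le Cp|v|,$$
where the middle step uses (S.1). ∎

In the setting of Theorem 2.1, let $\mu_g$ and $\Sigma_g$ be the mean and covariance of $S$ under $P_g$. The $\zeta_i$ remain independent under $P_g$, and $\Sigma_g$ is the derivative of $g\mapsto\mu_g$.

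**Lemma S.3.** *For $|g|\le1$ and all $v,w$:*

*(a) $e^{-2}\Sigma\preceq\Sigma_g\preceq e^2\Sigma$;*

*(b) $|\langle v,\mu_g-\Sigma g\rangle|\le C(v^\top\Sigma v)^{1/2}|g|_4^2$;*

*(c) $|v^\top(\Sigma_g-\Sigma)w|\le C(v^\top\Sigma v)^{1/2}|g|_4|w|_4$.*

*Proof.* Fix $i$, and let $\alpha,\beta,\gamma$ be the inner products of $\zeta_i$ with $v,w,g$. The density of $\zeta_i$ under $P_g$ is $q=e^\gamma/E_0e^\gamma\in[e^{-2},e^2]$. This gives (a), because a variance is a minimal mean square.

Next, $\|q-1-\gamma\|_2\le C\|\gamma\|_4^2$ and $\|q-1\|_4\le C\|\gamma\|_4$. The $i$th terms in (b) and (c) are
$$E_0[\alpha(q-1-\gamma)]\qquad\text{and}\qquad E_0[(q-1)\alpha\beta]-E_0[q\alpha]\,E_0[(q-1)\beta].$$
They are bounded by $C\|\alpha\|_2\|\gamma\|_4^2$ and $C\|\alpha\|_2\|\gamma\|_4\|\beta\|_4$. Sum over $i$ using Hölder's inequality. ∎

**Lemma S.4.** *Let $\nu_\theta$, $0\le\theta\le1$, be mutually absolutely continuous laws. Suppose that each $\nu_\theta(A)$ is continuously differentiable, with derivative $\int_Au_\theta\,d\nu_\theta$, and that $\|u_\theta\|_{\psi,\nu_\theta}\le C_1$. Then $\|F\|_{\psi,\nu_0}\le C_2\|F\|_{\psi,\nu_1}$ for all $F$, where $C_2$ depends only on $C_1$.*

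*Proof.* Let $y=\nu_\theta(A)>0$. Hölder's inequality with $p=\log(e/y)$ gives $|y'|\le eC_1y\log(e/y)$. So $\log\log(e/y)$ is $eC_1$-Lipschitz in $\theta$. It follows that $\nu_0(A)\le e\,\nu_1(A)^c$ with $c=e^{-eC_1}$. Take $A=\{|F|>x\}$. ∎

### S.2 Proof of Theorem 2.1

Fix $h\in H$ and let $\rho=|h|+\omega(h)$. Since $\mathsf D\le1$, we may assume that $\rho\log(2n)$ is below a small constant. In particular, $|h|\le1/2$.

**Step 1: a common space.** Let $t_0=4+\log n$, $u_0=1/t_0$ and $A_u=\Sigma(\mathrm{Id}+u\Sigma)^{-1}$, so that $A_u'=-A_u^2$. Under $\mathbb P_0$, take $S$ with its law under $P_0$, a standard Brownian motion $B$, and $G'\sim N(0,A_{u_0})$, all independent. Put
$$O_u=uS+B_u,\qquad W_u=O_u-\int_0^uE_0[S\mid O_r]\,dr,\qquad G=\int_0^{u_0}A_u\,dW_u+G'.$$
The law of $S$ given $(O_r)_{r\le u}$ depends only on $O_u$. By the innovation theorem, $W$ is a Brownian motion, and so $G\sim N(0,\Sigma)$. This construction does not depend on $h$.

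Define
$$d\mathbb P_h\propto e^{\langle h,S\rangle}d\mathbb P_0,\qquad d\mathbb Q_h\propto e^{\langle h,G\rangle}d\mathbb P_0.$$
By sufficiency, $\{\mathbb P_h\}$ and $\{\mathbb Q_h\}$ are equivalent to the two experiments in the theorem. Their log-likelihood ratio $\Lambda=\log(d\mathbb P_h/d\mathbb Q_h)$ equals $\langle h,S-G\rangle$ plus a constant.

We shall show that, under $\mathbb P_h$,
$$\|\Lambda-E\Lambda\|_\psi\le C\rho\log(2n). \tag{S.3}$$
This suffices. Indeed $Ee^{-\Lambda}=1$, so
$$\mathrm{KL}(\mathbb P_h\|\mathbb Q_h)=E\Lambda=\log Ee^{-(\Lambda-E\Lambda)}\le C\{\rho\log(2n)\}^2,$$
and Pinsker's inequality completes the proof.

**Step 2: a decomposition over scales.** Put $S_t=tO_{1/t}=S+\sqrt t\,\eta_t$. Under $\mathbb P_h$, $S$ has its law under $P_h$, and $\eta_t$ is standard Gaussian and independent of $S$. Write $e_t^g$ and $R_t^g$ for the objects of Lemma S.2 under $P_g$, and $R_t=R_t^0$.

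We have $A_{1/t}=tR_t$ and
$$d(A_uO_u)=A_u\,dW_u+A_u(E_0[S\mid O_u]-A_uO_u)\,du.$$
Integrating and substituting $t=1/u$ gives
$$\langle h,S-G\rangle=\langle h,S-R_{t_0}S_{t_0}-G'\rangle+\int_{t_0}^\infty\langle R_th,e_t^0(S_t)\rangle\frac{dt}t. \tag{S.4}$$

The first term equals $\langle(\mathrm{Id}-R_{t_0})h,S\rangle-\sqrt{t_0}\langle R_{t_0}h,\eta_{t_0}\rangle-\langle h,G'\rangle$. By (S.1) and Lemma S.3(a), its centered version has $\psi$-norm at most $C\sqrt{t_0}|h|$.

We claim that, for each $t\ge t_0$, there is a constant $c_t$ with
$$\|\langle R_th,e_t^0(S_t)\rangle-c_t\|_{\psi,\mathbb P_h}\le C\rho\min(1,n/t). \tag{S.5}$$
At the cost of a factor two, $c_t$ can be taken to be the mean. Minkowski's inequality in (S.4) then yields (S.3).

**Step 3: trading a tilt for a translation.** Fix $t\ge t_0$ and put $k=R_th$. Since $\Sigma\preceq n\,\mathrm{Id}$, we have $|k|\le|h|\min(1,n/t)$. Solve
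$$\dot g_\theta=-w_\theta,\qquad w_\theta=t(\Sigma_{g_\theta}+t)^{-1}h,\qquad g_0=h,\qquad0\le\theta\le1.$$
Then $|g_\theta|\le2|h|\le1$, and the derivative of $\mu_{g_\theta}+tg_\theta$ is $-th$. So $g=g_1$ satisfies
$$\mu_g+tg=\mu_h. \tag{S.6}$$

Let $\nu_\theta$ be the law of $S_t+\mu_h-\mu_{g_\theta}$ under $P_{g_\theta}$. Differentiating the tilt and the Gaussian shift shows that the score of this path is
$$E_{g_\theta}\big[-\langle w_\theta,S-\mu_{g_\theta}\rangle+t^{-1/2}\langle\Sigma_{g_\theta}w_\theta,\eta_t\rangle\,\big|\,S_t\big].$$
By (S.2), this is $-\langle h,e_t^{g_\theta}(S_t)\rangle$. By Lemma S.2, its $\psi$-norm is at most $C$. So Lemma S.4 applies to $(\nu_\theta)$.

Here $\nu_0$ is the law of $S_t$ under $P_h$. By (S.6), $\nu_1$ is the law of $S_t+tg$ under $P_g$. Bayes' formula gives
$$E_0[S\mid S_t=x]=E_g[S\mid S_t=x-tg].$$
Consequently, the function
$$F(x)=\big\langle k,\,E_0[S\mid S_t=x]-\mu_g-R_t^g(x-\mu_h)\big\rangle$$
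equals $\langle k,e_t^g(x-tg)\rangle$. Lemma S.2 gives $\|F\|_{\psi,\nu_1}\le C|k|$, and Lemma S.4 gives $\|F\|_{\psi,\nu_0}\le C|k|$.

With $b=(R_t^g-R_t)k$, we have
$$\langle k,e_t^0(S_t)\rangle=F(S_t)+\langle b,S_t-\mu_h\rangle+\text{constant}. \tag{S.7}$$

**Step 4: the linear term.** We first bound $|g|_4$. Let $v=g-k$. From (S.6) and $tk=\Sigma(h-k)$,
$$\mu_g-\mu_k+tv=(\mu_h-\Sigma h)-(\mu_k-\Sigma k).$$
Take the inner product with $v$. Parts (a) and (b) of Lemma S.3 give
$$e^{-2}v^\top\Sigma v\le C(v^\top\Sigma v)^{1/2}\omega(h).$$
Hence $|v|_4^4\le|v|^2v^\top\Sigma v\le C\omega(h)^2$, and so $|g|_4\le|k|_4+|v|_4\le C\omega(h)^{1/2}$.

Now let $w=(\mathrm{Id}-R_t)R_th$. The definition of $\omega$ gives $|w|_4\le\omega(h)^{1/2}\min(1,n/t)$. The resolvent identity gives $(\Sigma_g+t)b=(\Sigma_g-\Sigma)w$. Taking the inner product with $b$ and using parts (a) and (c) of Lemma S.3, we obtain
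$$\{b^\top(\Sigma_g+t)b\}^{1/2}\le C|g|_4|w|_4\le C\omega(h)\min(1,n/t).$$
By (S.1) and Lemma S.3(a), the same bound holds for $\|\langle b,S_t-\mu_h\rangle\|_{\psi,\mathbb P_h}$. Together with (S.7), this proves (S.5). ∎

### S.3 Proofs of Theorems 2.2 and 2.3

*Proof of Theorem 2.2.* Let $(\phi_{jk})_k$ be an orthonormal basis of $\mathcal W_j\ominus\mathcal W_{j-1}$. Then $\sum_k\phi_{jk}^2\le B_j$ almost surely. Let $\zeta_i$ consist of the values of $\phi_{jk}/\{(L+1)B_j\}^{1/2}$ at the $i$th observation, so that $|\zeta_i|\le1$.

Each $v$ corresponds to a vector $h$ with $|h|^2=(L+1)\sum_jB_j\|v_j\|_2^2$ and $h^\top\Sigma h=n\|v\|_2^2$. The matrix $\Sigma$ is scalar on each block $j$, so $F(\Sigma)$ only rescales the $v_j$. Therefore $\omega(h)\le\sqrt n(\sum_j\|v_j\|_4)^2$, and Theorem 2.1 applies. ∎

**Conventions.** From now on, $K$ denotes a quantity bounded by $C\{\bar N\log(2n)\}^a$ that may change from line to line. For densities, $\bar N=1$. We may assume that $Kr_n\le1$ for each of the finitely many $K$ that occur, since otherwise the theorems are trivial. In particular, $n$ is large and $\bar N\le n$. Put $\epsilon=n^{-s/(2s+d)}$. Then $\epsilon\le r_n$ and
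$$\sqrt n\,\epsilon^2=\epsilon^{1-d/(2s)}=r_n.$$

**Piecewise polynomials.** Let $\mathcal P_j$ be the piecewise polynomials of degree at most $s$ on the dyadic cubes of side $2^{-j}$. Taylor's formula and the equivalence of norms on polynomials, applied cube by cube, give three facts.

- (P1) $\|g\|_\infty^2\le C2^{jd}\|g\|_2^2$ on $\mathcal P_j$.
- (P2) Each $h\in\mathcal H(s,C)$ is within $C2^{-js}$ of $\mathcal P_j$ in supremum norm.
- (P3) The $L^2(\mathsf w)$ projection onto $\mathcal P_j$ has norm at most $C(\sup\mathsf w/\inf\mathsf w)^{1/2}$ on $L^\infty$.

Take $L=\lceil2s^{-1}\log_2n\rceil$. Let $\Pi_j$ be linear projections onto $\mathcal P_j$ with norm at most $K$ on $L^\infty$, and let $\Pi_{-1}=0$. Suppose $h\in\mathcal H(s,C)$ and $\|h\|_\infty\le K\epsilon$. By (P2), $h_j=(\Pi_j-\Pi_{j-1})h$ satisfies $\|h_j\|_\infty\le K\min(\epsilon,2^{-js})$. Since $2s>d$,
$$\sum_{j\le L}2^{jd}\|h_j\|_\infty^2\le Kr_n^2,\qquad \sum_{j\le L}\|h_j\|_\infty\le K\epsilon,\qquad \|h-\Pi_Lh\|_\infty\le Kn^{-2}. \tag{S.8}$$

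**Pilot estimators.** Choose $J$ with $2^{-Js}\asymp\epsilon$. Take an orthonormal basis $\{\phi\}$ of $\mathcal P_J$ whose elements are each supported on one cube. If all coefficients of a function in $\mathcal H(s,C)$ are estimated within $Kn^{-1/2}$, then the function is estimated within $K\epsilon$ in supremum norm.

This accuracy is attainable with probability at least $1-1/n$ in two cases. In the first, each coefficient has an unbiased Gaussian estimator with variance at most $K/n$. In the second, each is the mean of at least $n/3$ i.i.d. observed variables with variance at most $C$, and one takes the median of $C\log n$ block means. We round the estimate to a finite $\epsilon$-net of the parameter set.

**Localization.** Split the data experiment and the Gaussian experiment into halves, $\mathcal E_1\otimes\mathcal E_2$ and $\mathcal G_1\otimes\mathcal G_2$. Suppose that $\mathsf D(\mathcal E_i,\mathcal G_i)\le Kr_n$ on every supremum-norm ball of radius $K\epsilon$ around a point of the net.

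Use the pilot from $\mathcal E_1$ to choose the kernels between $\mathcal E_2$ and $\mathcal G_2$. This gives $\mathsf D(\mathcal E_1\otimes\mathcal E_2,\mathcal E_1\otimes\mathcal G_2)\le Kr_n+1/n$. Then use the pilot from $\mathcal G_2$ to exchange $\mathcal E_1$ and $\mathcal G_1$. The global distance is thus at most $Kr_n$.

It is therefore enough to exhibit pilots and to prove the local bound. We write the latter for sample size $n$; the proof for each half is identical.

*Proof of Theorem 2.3.* For the pilots, estimate the coefficients of $p$ from the values of $\phi$ at the sample points. In white noise, estimate the coefficients of $\sqrt p$ and square the resulting function.

Let $\|p-p_0\|_\infty\le K\epsilon$ and put $h=\log(p/p_0)-\int p_0\log(p/p_0)$. Then $h\in\mathcal H(s,C)$ and $\|h\|_\infty\le K\epsilon$. Let $P$ have density $p_0$, let $\Pi_j$ be the $L^2(p_0)$ projections, and let $\mathcal W_j$ consist of the centered elements of $\mathcal P_j$.

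Put $v=\Pi_Lh$. By (S.8), $P_v$ has density $p\{1+O(Kn^{-2})\}$, so its $n$-fold product is within $K/n$ of the true law. By (P1), (P3) and (S.8), Theorem 2.2 bounds by $Kr_n$ the distance to white noise with shift $\sqrt n\,v\sqrt{p_0}$.

Finally, $|\int p_0\log(p/p_0)|\le K\epsilon^2$, and a Taylor expansion gives
$$\sqrt n\,\|2(\sqrt p-\sqrt{p_0})-v\sqrt{p_0}\|_2\le K\sqrt n\,\epsilon^2=Kr_n.$$
The shift $2\sqrt{np_0}$ is known and can be added back. ∎

### S.4 Proof of Theorem 3.1

Let $P$ be the law of $\mathcal Z$. Put $T=4\sqrt{\log(2n)}$ and $\tilde\varepsilon_j=\varepsilon_j1\{|\varepsilon_j|\le T\}$. Define
$$\chi_j=E[\tilde\varepsilon_j\mid\mathcal Z]/\sigma(X_j),\qquad \tilde\ell(g)=\sum_jg(X_j)\chi_j,\qquad \tilde{\mathcal I}(g)=E\tilde\ell(g)^2.$$
The variable $\tilde\ell(g)$ is centered, and
$$\|\tilde\ell(g)\|_\infty\le K\|g\|_\infty,\qquad \|\ell(g)-\tilde\ell(g)\|_2\le Kn^{-2}\|g\|_\infty.$$

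**Step 1: the information form.** We have $E[\chi_jU_k\mid N,X]=1\{j=k\}E\tilde\varepsilon_1^2$, with $E\tilde\varepsilon_1^2\ge1/2$. Also $E[U_k^2\mid N,X]\le C$. Apply the Cauchy–Schwarz inequality to $\chi_jU_j$ and to $\tilde\ell(g)\sum_kg(X_k)U_k$, and use Jensen's inequality for the upper bounds. This gives
$$C^{-1}\le E[\chi_j^2\mid N,X]\le C,\qquad (C\bar N)^{-1}\|g\|_2^2\le\tilde{\mathcal I}(g)\le C\bar N\|g\|_2^2. \tag{S.9}$$
The same proof gives these bounds for $\mathcal I$.

Separating the terms $j=k$ from the others, we can write
$$\tilde{\mathcal I}(g,g')=\int gg'\mathsf w+\iint g(x)g'(y)\mathsf k(x,y)\,dx\,dy,\qquad C^{-1}\le\mathsf w\le C\bar N,\quad|\mathsf k|\le C\bar N^2.$$

Let $\Pi_j$ be the $\tilde{\mathcal I}$-orthogonal projection onto $\mathcal P_j$. Its normal equations say that $\Pi_jg$ is the $L^2(\mathsf w)$ projection of
$$g(y)+\mathsf w(y)^{-1}\int(g-\Pi_jg)(x)\,\mathsf k(x,y)\,dx.$$
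By (S.9), $\|g-\Pi_jg\|_2\le C\bar N\|g\|_2$. So (P3) shows that $\Pi_j$ has norm at most $K$ on $L^\infty$.

**Step 2: pilots.** The variables $Y_{i1}\phi(X_{i1})/f(X_{i1})$ are i.i.d., with mean $\int m\phi$ and bounded variance. In the Gaussian experiment, the lower bound on $\mathcal I$ and the Riesz representation give unbiased Gaussian estimators with variance at most $K/n$.

**Step 3: the local bound.** Subtract the center of the ball in both experiments. The parameter is then $h\in\mathcal H(s,2M)$ with $\|h\|_\infty\le K\epsilon$. Put $\mathcal W_j=\tilde\ell(\mathcal P_j)$ and $v=\tilde\ell(\Pi_Lh)$, so that $v_j=\tilde\ell(h_j)$. By (P1) and (S.9), we may take $B_j=K2^{jd}$. Theorem 2.2 and (S.8) show that $\{P_v^{\otimes n}\}$ is within $Kr_n$ of the Gaussian shift by $\sqrt n\,v\in L^2(P)$.

Since $\|v-\ell(h)\|_2\le Kn^{-2}$, this shift may be replaced by $\sqrt n\,\ell(h)$. The resulting experiment is $\mathcal G(n\mathcal I)$.

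It remains to compare $P_v$ with the true law of one record. Put $\delta_j=h(X_j)/\sigma(X_j)$, so that $|\delta|\le K\epsilon\le1$. The true likelihood ratio is
$$q=E\big[e^{\langle\delta,\varepsilon\rangle-|\delta|^2/2}\,\big|\,\mathcal Z\big].$$
By Jensen's inequality,
$$\|q-1-\ell(h)\|_2^2\le E\big(e^{|\delta|^2}-1-|\delta|^2\big)\le K\epsilon^4.$$
As $\|v\|_\infty\le K\epsilon\le1$, the density $q_v=dP_v/dP$ satisfies $q_v\ge e^{-2}$ and $\|q_v-1-v\|_2\le K\epsilon^2$. The Hellinger distance between the two laws is therefore at most $C\|q-q_v\|_2\le K\epsilon^2$. Their $n$-fold products are within total variation $K\sqrt n\,\epsilon^2=Kr_n$. ∎

### S.5 Proof of Theorem 3.2

Now let $\Pi_j$ be the unweighted $L^2$ projections. Row sums give $C^{-1}\mathrm{Id}\preceq V\preceq C\bar N\,\mathrm{Id}$. Replacing $m$ by $\Pi_Lm$ therefore changes both experiments by at most $K/n$.

Give $\mathcal P_L$ the Hilbert norm $|g|^2=(L+1)\sum_j2^{jd}\|g_j\|_2^2$. By (P1), $g(x)=\langle g,\Psi(x)\rangle$ with $|\Psi(x)|\le C$. Let $\Psi_i$ be the matrix with rows $\Psi(X_{ij})$, let $\Psi$ stack these matrices, and put $\Gamma_i=\Psi_i^\top\Psi_i$.

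Given the design, the information is $\hat{\mathcal I}=\Psi^\top V^{-1}\Psi$. Its mean is $\mathcal I_n$, and $\sum_iE\Gamma_i\preceq K\mathcal I_n$.

**Step 1: comparing the square roots.** We show that
$$E\|\hat{\mathcal I}^{1/2}-\mathcal I_n^{1/2}\|_{\rm op}^2\le K. \tag{S.10}$$
Let $V'$ be $V$ with all entries between curves more than $C\log n$ apart set to zero. For $\lambda=C\bar N$, put
$$Q=\lambda^{-1}\sum_{r\le C\bar N\log n}(\mathrm{Id}-V'/\lambda)^r.$$
With large constants, (B1) and the bounds on $V$ give $\|Q-V^{-1}\|_{\rm op}\le n^{-2}$. There is an integer $l\le K$ such that the block $Q_{ik}$ vanishes for $|i-k|>l$, and depends only on the designs of curves within distance $l$ of $i$.

Let $T_i$ be the symmetric part of $\Psi_i^\top\sum_kQ_{ik}\Psi_k$. Then
$$\Big\|\hat{\mathcal I}-\sum_iT_i\Big\|_{\rm op}\le C,\qquad \pm T_i\preceq\bar\Gamma_i:=C\sum_{|k-i|\le l}\Gamma_k.$$
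Also $\|\bar\Gamma_i\|_{\rm op}\le K$ and $\sum_iE\bar\Gamma_i\preceq K\mathcal I_n$.

For $t\ge1$ put $H_t=(\mathcal I_n+t)^{-1/2}$. If $\pm T\preceq\Gamma$, then $T^2\preceq\|\Gamma\|_{\rm op}\Gamma$. Hence the matrices $H_tT_iH_t$ have norm at most $K/t$, and their expected squares sum to at most $(K/t)\mathrm{Id}$. They are independent within each residue class modulo $2l+1$.

We use the matrix Bernstein inequality (Tropp, 2012, Theorem 1.4). For independent centered symmetric $D\times D$ matrices $M_i$ with $\|M_i\|_{\rm op}\le b$ and $\|\sum_iEM_i^2\|_{\rm op}\le\nu$, it states that
$$P\Big(\Big\|\sum_iM_i\Big\|_{\rm op}\ge y\Big)\le2D\exp\{-y^2/(2\nu+2by/3)\}.$$
Here $D\le n^C$. So $\kappa_t=\|H_t(\hat{\mathcal I}-\mathcal I_n)H_t\|_{\rm op}$ satisfies $\|\kappa_t\|_2\le Kt^{-1/2}$.

Now use the formula
$$\hat{\mathcal I}^{1/2}-\mathcal I_n^{1/2}=\frac1\pi\int_0^\infty\sqrt t\,\{(\mathcal I_n+t)^{-1}-(\hat{\mathcal I}+t)^{-1}\}\,dt.$$
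The matrix in braces has norm at most $1/t$, and at most $Cn^2/t^2$. Its norm is also at most $2\kappa_t/t$: use a Neumann series if $\kappa_t\le1/2$, and the bound $1/t$ otherwise. Apply these three bounds on $(0,1)$, $(n^4,\infty)$ and $[1,n^4]$ respectively. Minkowski's inequality gives (S.10).

**Step 2: exchanging the information.** Given the design, add to and subtract from the data an independent $N(0,V)$ vector. This yields an equivalent pair $Y^+,Y^-$ of conditionally independent $N(m(X),2V)$ vectors. By sufficiency, either may be replaced by an observation of $N(\hat{\mathcal I}^{1/2}m,2\,\mathrm{Id})$.

By (B1), $n^{-1}\sum_iY_{i1}^+\phi(X_{i1})/f(X_{i1})$ is unbiased for $\int m\phi$, with variance at most $C/n$. The resulting $\hat m\in\mathcal P_J$ satisfies
$$E|\hat m-m|^2\le K\big(2^{2Jd}/n+2^{-J(2s-d)}\big)\le Kr_n^2.$$

Subtract $(\hat{\mathcal I}^{1/2}-\mathcal I_n^{1/2})\hat m$ from the observation that replaces $Y^-$. Given the design and $Y^+$, this map is invertible. It produces $N(\mathcal I_n^{1/2}m,2\,\mathrm{Id})$ with expected total variation error at most
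$$E|(\hat{\mathcal I}^{1/2}-\mathcal I_n^{1/2})(m-\hat m)|\le Kr_n,$$
by (S.10) and the Cauchy–Schwarz inequality.

Since $\mathcal I_n(g)\ge n\|g\|_2^2/K$, the new observation supplies a pilot of the same accuracy. Use it to exchange $Y^+$ in the same way. What remains is $\mathcal G(\mathcal I_n)$ together with an independent ancillary design. ∎

### S.6 Proof of Corollary 4.1

By Theorem 3.1, we may work in $\mathcal G(n\mathcal I)$. By (S.9), both $\mathcal I^{1/2}$ and $\tau_*$ are norms equivalent to the $L^2$ norm.

Choose a smooth $g_*$ with $2\langle m,g_*\rangle>c$ and with $\mathcal I(g_*)^{1/2}$ arbitrarily close to $c/\{2\tau_*(m)\}$. For large $n$, the function $m+n^{-1/2}(g-g_*)$ belongs to the null. The Neyman–Pearson lemma bounds the power by $\Phi(\mathcal I(g_*)^{1/2}-z_{1-\alpha})+o(1)$, which proves the upper bound.

For attainment, split the experiment into independent parts with informations $(n-n')\mathcal I$ and $n'\mathcal I$, where $n'=n-n/\log n$. Write $m'$ for the true mean. Since $s>d/2$, the first part gives a pilot with $\|\hat m-m'\|_2=o_P(n^{-1/4})$. Given $\hat m$, the second part gives a statistic $T\sim N(\langle\hat m,m'\rangle,\tau_*^2(\hat m)/n')$.

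Reject when
$$2T-\|\hat m\|_2^2>\Delta+2z_{1-\alpha}\tau_*(\hat m)/\sqrt{n'}.$$
The left side has conditional mean $\|m'\|_2^2-\|\hat m-m'\|_2^2$, so the level is at most $\alpha$. At $m'=m+n^{-1/2}g$, the power converges to the stated bound. ∎
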